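\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Neumann eigenvalues of uniformly convex domains]{The ball minimizes the first Neumann eigenvalue\\ among uniformly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex domain of $\R^n$ whose principal curvatures are at least $1/R$ has first nontrivial Neumann eigenvalue at least that of the ball of radius $R$, and that only this ball attains the bound. The result holds in every dimension, and more generally for compact manifolds whose sectional curvature is bounded below by a nonnegative constant. It is one endpoint of a family of estimates whose other endpoint is the Payne--Weinberger inequality.
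\end{abstract}

\maketitle

\section{Introduction}

This paper determines the best lower bound, in terms of the least curvature of the boundary, for the first nontrivial eigenvalue $\mu_1(M)$ of the problem
\begin{equation*}
\left\{
\begin{array}{ll}
-\Delta u=\mu u & \text{in } M,\\[1mm]
\partial_\nu u=0 & \text{on } \partial M.
\end{array}
\right.
\end{equation*}
Here $M$ is a bounded domain of $\R^n$ or a compact Riemannian manifold with boundary, $n\ge2$, and $\nu$ is the exterior unit normal. Equivalently,
\begin{equation*}
\mu_1(M)=\min\left\{\frac{\int_M|Du|^2}{\int_M u^2}:\ u\in H^1(M)\setminus\{0\},\ \int_M u=0\right\},
\end{equation*}
so that $1/\mu_1(M)$ is the Poincar\'e constant of $M$.

Lower bounds are delicate because $\mu_1$ is not monotone under inclusion. For a convex domain $\Omega\subset\R^n$ of diameter $d(\Omega)$, Payne and Weinberger \cite{PW} obtained
\begin{equation}\label{PW}
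\mu_1(\Omega)\ge\frac{\pi^2}{d(\Omega)^2}.
\end{equation}
Brandolini, Chiacchio and Trombetti \cite{BCT} found a bound for all Lipschitz domains, valid also for the $p$-Laplacian. For $p=2$ it reads
\begin{equation}\label{BCT}
\mu_1(\Omega)\ge 2^{2/n}\left(\frac{K_n(\Omega)}{n\omega_n^{1/n}}\right)^2\lambda^D(\Omega^\sharp),
\end{equation}
where $K_n(\Omega)$ is the relative isoperimetric constant, $\omega_n$ is the volume of the unit ball, and $\lambda^D(\Omega^\sharp)$ is the first Dirichlet eigenvalue of the ball $\Omega^\sharp$ with the volume of $\Omega$. Both estimates become sharp along collapsing domains (see also \cite{Sh}), and neither is exact on the ball.

Under the other classical boundary conditions, the ball is known to be the minimizer once the curvatures of $M$ and of $\partial M$ are bounded from below. See Kasue \cite{K2} for the Dirichlet problem and Savo \cite{Sa} for the Robin problem. For the Steklov problem, see Payne \cite{P} and Xia and Xiong \cite{XX}, who proved a conjecture of Escobar \cite{E2} in nonnegative sectional curvature. We establish the corresponding theorem for the Neumann problem.

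Given $K\ge0$ and $\Lambda>0$, let $B_{K,\Lambda}$ be the geodesic ball, in the simply connected $n$-dimensional space of constant curvature $K$, whose boundary has principal curvatures $\Lambda$.

\begin{theorem}\label{main}
Let $K\ge0$ and $\Lambda>0$. Let $M$ be a smooth, compact, connected Riemannian $n$-manifold with nonempty boundary. Assume that the sectional curvatures of $M$ are at least $K$ and that the principal curvatures of $\partial M$ are at least $\Lambda$. Then
\begin{equation}\label{estimate}
\mu_1(M)\ge\mu_1(B_{K,\Lambda}),
\end{equation}
and equality holds if and only if $M$ is isometric to $B_{K,\Lambda}$.
\end{theorem}

In $\R^n$ no smoothness is needed. Let $B_R$ denote a Euclidean ball of radius $R$.

\begin{corollary}\label{euclid}
Let $\Omega\subset\R^n$ be the interior, assumed nonempty, of the intersection of a nonempty family of closed balls of radius $R$. Then
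\begin{equation*}
\mu_1(\Omega)\ge\mu_1(B_R),
\end{equation*}
and equality holds if and only if $\Omega$ is a ball of radius $R$.
\end{corollary}

Together with the Szeg\H o--Weinberger inequality \cite{W}, this places the eigenvalue between those of two balls:
$\mu_1(B_R)\le\mu_1(\Omega)\le\mu_1(\Omega^\sharp)$.

The closest earlier result is due to Aryan, Han and Zhu \cite{AHZ}. They compare the whole Neumann spectrum with that of the unit ball for two classes of manifolds: nonnegatively curved two-dimensional discs with boundary curvature identically one, and strictly convex free boundary hypersurfaces of the unit ball. These classes contain no Euclidean domain other than the ball. In dimension two this restriction is mild, and the main novelty of Theorem \ref{main} is in dimensions $n\ge3$. There, to our knowledge, only non-sharp bounds were available, even in $\R^n$ (see \cite{GS,BJ} and Section 3).

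To prove \eqref{estimate} we show that solutions of the Neumann heat equation retain a two-point bound
\[
u(x,t)-u(y,t)\le c\,e^{-\lambda t}\,\omega(x,y).
\]
We use the reflection coupling in the form given to it by Andrews and Clutterbuck \cite{AC} (see also \cite{CW}). In their argument $\omega$ depends only on the distance $d(x,y)$. We take instead
\[
\omega(x,y)=\Psi\big(\tfrac12 d(x,y)\big)\sqrt{\phi(r(x))\,\phi(r(y))},
\]
where $r$ is the radius of $B_{K,\Lambda}$ minus the distance to $\partial M$. Weights depending on position have appeared in coupling arguments before, for instance in \cite{EGZ}, and the convexity of $r^2$ is also the geometric input of \cite{XX}. The point here is that the interaction between $\Psi$ and $\phi$ raises the dimension of the radial equation for $\phi$ from $n$ to $n+2$. This is exactly the equation satisfied by $\phi$ when $x_1\phi(|x|)$ is an eigenfunction of the Euclidean ball.

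Other choices of $\Psi$ and $\phi$ give a one-parameter family of estimates involving the diameter and the inradius (Theorem \ref{family}). It joins \eqref{PW} to \eqref{estimate} and settles the equality case. We also obtain a gradient bound for the heat equation with the optimal rate and a constant independent of the dimension (Corollary \ref{gradient}).

\section{A weighted two-point inequality}

Throughout this section $(M,g)$ satisfies the assumptions of Theorem \ref{main}. We first fix the notation and prove three auxiliary lemmas.

Let $\sn$ be the solution of $\sn''+K\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and put
\[
\cs=\sn',\qquad \ct=\frac{\cs}{\sn},\qquad \tn=\frac{\sn}{\cs},\qquad m(t)=\int_0^t\sn .
\]
Then $\cs^2+K\sn^2=1$ and $m''=\cs=1-Km$. When $K=0$ we have $\sn(t)=t$, $\cs=1$ and $m(t)=t^2/2$. The radius $R$ of $B_{K,\Lambda}$ is determined by
\[
\ct(R)=\Lambda,\qquad 0<R<\frac{\pi}{2\sqrt K},
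\]
where the last quantity is $+\infty$ if $K=0$.

We write $d(M)$ for the diameter of $M$ and $\rho(M)=\max_M d(\cdot,\partial M)$ for its inradius. We shall use the following theorem of Kasue \cite[Theorem A]{K1}, which needs only the corresponding bounds on the Ricci and mean curvatures:
\begin{equation}\label{kasue}
\rho(M)\le R,\quad\text{with equality only if $M$ is isometric to }B_{K,\Lambda}.
\end{equation}
For the rest of this section we assume that $\rho(M)<R$, and we set
\[
r=R-d(\cdot,\partial M)>0,\qquad h=m\circ r .
\]
Since $\partial M$ is strictly convex, any two points of $M$ are joined by a minimizing geodesic which meets $\partial M$ at most at its endpoints.

The function $r$ is smooth near $\partial M$, and $Dr=\nu$ on $\partial M$. In the interior we replace it by lower barriers. The next lemma is the classical Hessian comparison, in the form we need.

\begin{lemma}\label{barrier}
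For each interior point $x$ there is a smooth function $r_x\le r$, defined near $x$, such that at the point $x$
\begin{equation}\label{hess}
r_x=r,\qquad |Dr_x|=1,\qquad D^2r_x\ge\ct(r)\,(g-dr_x\otimes dr_x).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta:[0,\delta]\to M$ be a shortest unit speed geodesic from $\partial M$ to $x$, so that $r(x)=R-\delta$. Write $v\in T_xM$ as $v=v_0\zeta'(\delta)+v^\perp$, extend $v^\perp$ by parallel transport, and put
\[
V(t)=\frac t\delta\,v_0\,\zeta'(t)+\frac{\sn(R-t)}{\sn(R-\delta)}\,v^\perp(t).
\]
For small $v$ choose curves $\zeta_v$ in $M$ from $\partial M$ to $\exp_xv$, depending smoothly on $v$, such that $\zeta_0=\zeta$ and $\tau\mapsto\zeta_{\tau v}$ has variation field $V$. For instance, one can exponentiate $V$ in an auxiliary metric which is a product in Fermi coordinates near $\partial M$ and equals $g$ near $x$. Let $L(v)$ be the length of $\zeta_v$, and define $r_x(\exp_xv)=R-L(v)$. Then $r_x\le r$, with equality at $x$.

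The first variation of length is $v_0$, so $Dr_x(x)=-\zeta'(\delta)$. Let $\II$ be the second fundamental form of $\partial M$. The second variation formula gives
\begin{align*}
\frac{d^2}{d\tau^2}L(\tau v)\Big|_{\tau=0}
&\le\int_0^\delta\big(|(V^\perp)'|^2-K|V^\perp|^2\big)\,dt-\II(V(0),V(0))\\
&\le\frac{|v^\perp|^2}{\sn^2(r(x))}\left(\int_{r(x)}^R(\cs^2-K\sn^2)\,dt-\Lambda\sn^2(R)\right).
\end{align*}
Since $\cs^2-K\sn^2=(\sn\cs)'$ and $\Lambda\sn^2(R)=\sn(R)\cs(R)$, the last expression equals $-\ct(r(x))|v^\perp|^2$.
\end{proof}

For $x\in\partial M$ we simply put $r_x=r$. In all cases we write $h_x=m\circ r_x$, so that $h_x\le h$ near $x$, with equality at $x$. At an interior point, \eqref{hess} yields
\begin{equation}\label{hessh}
D^2h_x(x)\ge\cs(r(x))\,g=(1-Kh(x))\,g .
\end{equation}

\begin{lemma}\label{chord}
Let $x\ne y$, let $2s=d(x,y)$, and let $\gamma:[-s,s]\to M$ be a minimizing unit speed geodesic from $y$ to $x$. Then $s\le R$ and
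\begin{equation}\label{chordineq}
\ct(s)\,\langle Dh_x(x),\gamma'(s)\rangle\ \ge\ \cs(r(x))+\frac{h(x)-h(y)}{2\sn^2(s)} .
\end{equation}
In particular, if $x\in\partial M$, then
\begin{equation}\label{angle}
\ct(s)\,\langle\nu,\gamma'(s)\rangle\ge\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Put $f=h\circ\gamma$. Fix $b\in(0,s]$ with $b<\pi/(2\sqrt K)$, and let
\[
\bar f(t)=m(t)+A\cs(t)+B\sn(t)
\]
be the solution of $\bar f''+K\bar f=1$ with $\bar f(\pm b)=f(\pm b)$.

We claim that $f\le\bar f$ on $[-b,b]$. Choose $k>\sqrt K$ with $kb<\pi/2$. If the claim fails, then $(f(t)-\bar f(t))/\cos(kt)$ has a positive maximum $c$ at some $t_0\in(-b,b)$. The smooth function $z=h_{\gamma(t_0)}\circ\gamma-\bar f$ satisfies $z(t)\le c\cos(kt)$ near $t_0$, with equality at $t_0$. Hence
\[
z''(t_0)\le-k^2z(t_0)<-Kz(t_0),
\]
which contradicts \eqref{hessh}.

The claim gives $A=\bar f(0)\ge f(0)\ge0$, and therefore
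\[
m(b)\le m(b)+A\cs(b)=\tfrac12\big(f(b)+f(-b)\big)\le m(R).
\]
Thus every admissible $b$ is at most $R$. Since $R<\pi/(2\sqrt K)$, it follows that $s\le R$, and we may take $b=s$.

To the left of $s$ we now have $h_x\circ\gamma\le f\le\bar f$, with equality at $s$. Consequently $\langle Dh_x(x),\gamma'(s)\rangle\ge\bar f'(s)$. Moreover
\begin{gather*}
\bar f'(s)=(1-KA)\sn(s)+B\cs(s),\qquad B=\frac{h(x)-h(y)}{2\sn(s)},\\
\cs(r(x))=1-K\bar f(s)=(1-KA)\cs(s)-KB\sn(s).
\end{gather*}
Hence $\ct(s)\bar f'(s)=\cs(r(x))+B/\sn(s)$, which proves \eqref{chordineq}. If $x\in\partial M$, then $Dh_x(x)=\sn(R)\nu$ and $h(x)\ge h(y)$, and \eqref{angle} follows.
\end{proof}

The two factors of the weight come from two Sturm--Liouville problems. For $\theta\in[0,1]$, $0<\ell\le R$ and $0\le a<R$, put $N=n-1+2\theta$ and define
\begin{align}
\lambda_\theta(\ell)&=\inf_{\Psi(0)=0}
\frac{\displaystyle\int_0^\ell(\Psi')^2\cs^{n-1}dt-\theta\ct(\ell)\cs^{n-1}(\ell)\,\Psi(\ell)^2}{\displaystyle\int_0^\ell\Psi^2\cs^{n-1}dt},\label{lambda}\\[2mm]
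\sigma_\theta(a)&=\inf_{\phi}
\frac{\displaystyle\int_a^R(\phi')^2\sn^{N}dt+\theta\Lambda\sn^{N}(R)\,\phi(R)^2}{\displaystyle\int_a^R\phi^2\sn^{N}dt}.\label{sigma}
\end{align}
The infima are taken over nonzero Lipschitz functions. For $a>0$ both problems are regular. Thus their values depend continuously on the parameters, and they have smooth minimizers, positive on $(0,\ell]$ and on $[a,R]$ respectively. These satisfy
\begin{equation}\label{odePsi}
\left\{
\begin{array}{l}
\Psi''-(n-1)K\tn\,\Psi'+\lambda_\theta(\ell)\Psi=0,\\[1mm]
\Psi(0)=0,\qquad \Psi'(\ell)=\theta\ct(\ell)\Psi(\ell),
\end{array}
\right.
\end{equation}
and
\begin{equation}\label{odephi}
\left\{
\begin{array}{l}
\phi''+(n-1+2\theta)\ct\,\phi'+\sigma_\theta(a)\phi=0,\\[1mm]
\phi'(a)=0,\qquad \phi'(R)=-\theta\Lambda\phi(R).
\end{array}
\right.
\end{equation}
For $\theta=1$ the positive function $\sn$ solves \eqref{odePsi} with eigenvalue $nK$. Since minimizers of \eqref{lambda} do not vanish at $\ell$, we get
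\begin{equation}\label{nK}
\lambda_1(\ell)=nK,\qquad \lambda_\theta(\ell)>nK\quad\text{for }\theta<1 .
\end{equation}

\begin{lemma}\label{ode}
Let $0<\theta\le1$ and $0<a<R$, and let $\Psi$, $\phi$ be the minimizers above. Then:
\begin{itemize}
\item[(i)] $\Psi'/\Psi\ge\theta\ct>0$ on $(0,\ell]$;
\item[(ii)] the function $G=-\dfrac{\phi'}{\phi\,\sn}$ satisfies $G>0$ and $G'>0$ on $(a,R]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The case $\theta=1$ is clear, so let $\theta<1$ and write $\lambda=\lambda_\theta(\ell)$. The function $H=\tn\,\Psi'/\Psi$ satisfies $H(0^+)=1$, $H(\ell)=\theta$ and
\[
H'=\ct\,H(1-H)+\tn\,(nKH-\lambda).
\]
If $\inf H<\theta$, then $H$ has an interior minimum at which $H<1$. At that point we differentiate the equation and use $H'=0$ and $\ct'=-\ct^2\tn'$. By \eqref{nK} we obtain
\[
H''=2\tn'\,(nKH-\lambda)<0,
\]
which is impossible at a minimum.

(ii) By \eqref{odephi} we have $G(a)=0$ and
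\begin{equation}\label{riccati}
\sn\,G'=\sigma_\theta(a)-(N+1)\cs\,G+\sn^2G^2 .
\end{equation}
Since $\sigma_\theta(a)>0$, it follows that $G'(a)>0$. At a first zero of $G'$ in $(a,R]$ we would have $G>0$ and $G''\le0$. But differentiating \eqref{riccati} there gives
\[
G''=G\big((N+1)K+2\cs\,G\big)>0. \qedhere
\]
\end{proof}

We can now define the weight. Fix
\[
0<\eta<\theta\le1,\qquad 0<a<R-\rho(M),\qquad \ell=\tfrac12d(M),
\]
and note that $\ell\le R$ by Lemma \ref{chord}. Let $\Psi$ be a positive minimizer for $\lambda_\theta(\ell)$, and let $\phi$ be a positive minimizer for $\sigma_\eta(a)$. The gap between $\eta$ and $\theta$ serves only to make a boundary inequality strict. Set
\begin{equation}\label{omega}
\omega(x,y)=\Psi\big(\tfrac12d(x,y)\big)\sqrt{\phi(r(x))\,\phi(r(y))},\qquad
\lambda=\lambda_\theta(\ell)+\sigma_\eta(a).
\end{equation}
We continue $\Psi$ slightly beyond $\ell$ as a solution of its equation. It remains increasing, by Lemma \ref{ode}(i).

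\begin{proposition}\label{touch}
Let $u\in C^2(M)$ satisfy $\partial_\nu u=0$ on $\partial M$, and let $c>0$. Suppose that the function
\[
(x',y')\longmapsto u(x')-u(y')-c\,\omega(x',y')
\]
attains its maximum over $M\times M$ at a pair $(x,y)$ with $x\neq y$. Then $x$ and $y$ are interior points, and
\begin{equation}\label{super}
\Delta u(x)-\Delta u(y)\le-c\,\lambda\,\omega(x,y).
\end{equation}
\end{proposition}

\begin{proof}
Let $s$ and $\gamma$ be as in Lemma \ref{chord}.

\smallskip
\emph{Step 1: the points are interior.} Suppose that $x\in\partial M$, and put $x_\tau=\exp_x(-\tau\nu)$ for small $\tau>0$. Then $r(x_\tau)=R-\tau$, and the first variation formula gives
\[
d(x_\tau,y)\le2s-\tau\langle\nu,\gamma'(s)\rangle+o(\tau).
\]
Using $\phi'(R)=-\eta\Lambda\phi(R)$, Lemma \ref{ode}(i) and \eqref{angle}, we obtain
\begin{align*}
\log\frac{\omega(x_\tau,y)}{\omega(x,y)}
&\le\frac\tau2\left(\eta\Lambda-\frac{\Psi'(s)}{\Psi(s)}\langle\nu,\gamma'(s)\rangle\right)+o(\tau)\\
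&\le-\frac\tau2(\theta-\eta)\Lambda+o(\tau).
\end{align*}
Since $u(x_\tau)=u(x)+o(\tau)$, this contradicts maximality. The same argument excludes $y\in\partial M$. Hence $\gamma$ lies in the interior of $M$.

\smallskip
\emph{Step 2: smooth upper bounds for $\omega$.} Let $e_1=\gamma',e_2,\dots,e_n$ be a parallel orthonormal frame along $\gamma$. For small $|\tau|$ we put
\[
x_1(\tau)=\gamma(s+\tau),\qquad y_1(\tau)=\gamma(-s-\tau),\qquad s_1(\tau)=s+\tau,
\]
where $\gamma$ has been prolonged as a geodesic. For $i\ge2$ we put
\[
x_i(\tau)=\exp_x(\tau e_i),\qquad y_i(\tau)=\exp_y(\tau e_i),
\]
and we let $2s_i(\tau)$ be the length of the curve
\[
t\longmapsto\exp_{\gamma(t)}\Big(\tau\frac{\cs(t)}{\cs(s)}e_i(t)\Big),\qquad -s\le t\le s,
\]
which joins $y_i(\tau)$ to $x_i(\tau)$. For $i\ge2$ we have $s_i'(0)=0$ and, by the second variation formula,
\[
s_i''(0)\le\frac1{2\cs^2(s)}\int_{-s}^s\big(K^2\sn^2-K\cs^2\big)\,dt=-K\tn(s).
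\]
Since $\Psi'>0$, equation \eqref{odePsi} gives
\begin{equation}\label{one}
\sum_{i=1}^n(\Psi\circ s_i)''(0)\le-\lambda_\theta(\ell)\,\Psi(s).
\end{equation}

Next let $\psi_x=\phi\circ r_x$ and $\psi_y=\phi\circ r_y$, and define
\[
w_i(\tau)=\tfrac12\log\psi_x(x_i(\tau))+\tfrac12\log\psi_y(y_i(\tau)),\qquad
W_i=(\Psi\circ s_i)\,e^{w_i}.
\]
Because $\Psi$ increases and $\phi$ decreases, $\omega(x_i(\tau),y_i(\tau))\le W_i(\tau)$, with equality at $\tau=0$. Thus each function
\[
\tau\longmapsto u(x_i(\tau))-u(y_i(\tau))-c\,W_i(\tau)
\]
has a local maximum at $\tau=0$. Summing the second derivatives, we get
\begin{equation}\label{sum}
\Delta u(x)-\Delta u(y)\le c\sum_{i=1}^nW_i''(0).
\end{equation}
By \eqref{one},
\begin{equation}\label{expand}
\frac{\sum_iW_i''(0)}{\omega(x,y)}\le-\lambda_\theta(\ell)
+\sum_{i=1}^n\big(w_i''(0)+w_i'(0)^2\big)+2\frac{\Psi'(s)}{\Psi(s)}w_1'(0).
\end{equation}

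\smallskip
\emph{Step 3: the last two terms in \eqref{expand}.} Let $G$ be associated with $\phi$ as in Lemma \ref{ode}(ii). Write $G_x=G(r(x))$, $G_y=G(r(y))$ and
\[
P=\cs(r(x))\,G_x+\cs(r(y))\,G_y>0 .
\]
We use \eqref{hess}, the inequality $\phi'<0$, and \eqref{odephi} with $\eta$ in place of $\theta$. They give
\[
\frac{\Delta\psi_x}{\psi_x}(x)\le\frac{\phi''+(n-1)\ct\,\phi'}{\phi}(r(x))
=-\sigma_\eta(a)+2\eta\cs(r(x))\,G_x,
\]
and likewise at $y$. The square of an average is at most the average of the squares, so
\begin{equation}\label{two}
\begin{aligned}
\sum_{i=1}^n\big(w_i''(0)+w_i'(0)^2\big)
&\le\frac12\left(\frac{\Delta\psi_x}{\psi_x}(x)+\frac{\Delta\psi_y}{\psi_y}(y)\right)\\
&\le-\sigma_\eta(a)+\eta P .
\end{aligned}
\end{equation}

The mixed term cancels the error $\eta P$. Indeed $D\log\psi_x(x)=-G_x\,Dh_x(x)$, and likewise at $y$, so
\[
-2w_1'(0)=G_x\langle Dh_x(x),\gamma'(s)\rangle+G_y\langle Dh_y(y),-\gamma'(-s)\rangle .
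\]
We apply \eqref{chordineq} at both ends of $\gamma$. Since $G$ and $m$ are both increasing,
\[
-2\ct(s)\,w_1'(0)\ \ge\ P+\frac{(G_x-G_y)\big(h(x)-h(y)\big)}{2\sn^2(s)}\ \ge\ P .
\]
In particular $w_1'(0)<0$, and Lemma \ref{ode}(i) yields
\begin{equation}\label{three}
2\frac{\Psi'(s)}{\Psi(s)}w_1'(0)\le-\theta P\le-\eta P .
\end{equation}
Substituting \eqref{two} and \eqref{three} into \eqref{expand}, and using \eqref{sum}, we arrive at \eqref{super}.
\end{proof}

\begin{theorem}[Two-point inequality]\label{heat}
Let $\omega$ and $\lambda$ be given by \eqref{omega}. Let $u$ solve $u_t=\Delta u$ in $M\times(0,\infty)$, with $\partial_\nu u=0$ and continuous initial datum $u_0$. If $c>0$ and $u_0(x)-u_0(y)\le c\,\omega(x,y)$ on $M\times M$, then
\begin{equation}\label{decay}
u(x,t)-u(y,t)\le c\,e^{-\lambda t}\,\omega(x,y)\qquad\text{for all }x,y\in M,\ t\ge0 .
\end{equation}
\end{theorem}

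\begin{proof}
Fix $\varepsilon,T>0$, and suppose that
\[
Z(x,y,t)=u(x,t)-u(y,t)-c\,e^{-\lambda t}\omega(x,y)-\varepsilon t
\]
has a positive maximum on $M\times M\times[0,T]$. At a maximum point we have $t>0$, $x\ne y$ and $\partial_tZ\ge0$. On the other hand, Proposition \ref{touch} gives
\[
\partial_tZ=\Delta u(x,t)-\Delta u(y,t)+c\lambda e^{-\lambda t}\omega(x,y)-\varepsilon\le-\varepsilon .
\]
Hence $Z\le0$, and we let $\varepsilon\to0$.
\end{proof}

\begin{theorem}\label{family}
Let $M$ satisfy the assumptions of Theorem \ref{main}, and let $\rho(M)<R$. Then
\begin{equation}\label{interp}
\mu_1(M)\ge\lambda_\theta\big(\tfrac12d(M)\big)+\sigma_\theta\big(R-\rho(M)\big)
\qquad\text{for every }\theta\in[0,1].
\end{equation}
\end{theorem}

\begin{proof}
Let $\theta>0$, and let $u_1$ be an eigenfunction for $\mu_1(M)$. Since $\Psi'(0)>0$, the weight $\omega(x,y)$ is bounded below by a positive multiple of $d(x,y)$. As $u_1$ is Lipschitz, Theorem \ref{heat} applies to $e^{-\mu_1(M)t}u_1$ for some $c>0$.

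We choose $x,y$ with $u_1(x)>u_1(y)$ and let $t\to\infty$ in \eqref{decay}. This gives
\[
\mu_1(M)\ge\lambda_\theta(\ell)+\sigma_\eta(a).
\]
Now let $\eta\uparrow\theta$ and $a\uparrow R-\rho(M)$. The case $\theta=0$ follows by continuity.
\end{proof}

\section{Proof of Theorem \ref{main} and comparison with earlier results}

\subsection{Proof of Theorem \ref{main} and of its consequences}

By \eqref{kasue}, if $M$ is not isometric to $B=B_{K,\Lambda}$ then $a=R-\rho(M)>0$. We must show that $\mu_1(M)>\mu_1(B)$ in this case. From \eqref{interp} with $\theta=1$ and \eqref{nK} we get
\begin{equation}\label{strict}
\mu_1(M)\ge nK+\sigma_1(a)>nK+\sigma_1(0).
\end{equation}
To see the strict inequality, extend a positive minimizer for $\sigma_1(a)$ to $[0,a]$ by the constant value $\phi(a)$. The numerator in \eqref{sigma} is positive and does not change, while the denominator increases.

It remains to verify that
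\begin{equation}\label{ball}
\mu_1(B)\le nK+\sigma_1(0).
\end{equation}
Let $(r,\xi)\in(0,R]\times\mathbb S^{n-1}$ be polar coordinates on $B$. The function $X=\sn(r)\,\xi_1$ satisfies $-\Delta X=nKX$ in $B$ and $\partial_\nu X=\Lambda X$ on $\partial B$. For any Lipschitz function $\phi$ on $[0,R]$, the function $v=X\phi(r)$ has mean zero. Integrating by parts,
\begin{align*}
\int_B|Dv|^2&=\int_BX^2(\phi')^2+\int_B\langle DX,D(X\phi^2)\rangle\\
&=\int_BX^2(\phi')^2+\Lambda\int_{\partial B}X^2\phi^2+nK\int_Bv^2 .
\end{align*}
The volume element is $\sn^{n-1}(r)\,dr\,d\xi$. Hence the Rayleigh quotient of $v$ equals $nK$ plus the quotient in \eqref{sigma} with $a=0$ and $\theta=1$. This proves \eqref{ball}, and with it Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{euclid}]
Suppose that $\Omega$ is not a ball of radius $R$. Since it is contained in one, $\rho(\Omega)<R$. Let $(z_i)$ be a sequence dense in the set of centres, and put
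\[
f(x)=\sup_i|x-z_i|^2,\qquad f_j(x)=\frac1j\log\sum_{i=1}^je^{\,j|x-z_i|^2}.
\]
Then $\Omega=\{f<R^2\}$, and the convex functions $f_j$ converge to $f$ locally uniformly. Hence for large $j$ the sets $\Omega_j=\{f_j\le R^2\}$ are smooth convex bodies, and they converge to $\overline\Omega$ in the Hausdorff distance.

We have $D^2f_j\ge2I$. On $\Omega_j$ we also have
\[
|Df_j|\le2\max_{i\le j}|x-z_i|\le2R.
\]
So the principal curvatures of $\partial\Omega_j$ are at least $1/R$. Moreover $\rho(\Omega_j)\to\rho(\Omega)$. Finally $\limsup_j\mu_1(\Omega_j)\le\mu_1(\Omega)$, because functions in $C^\infty(\R^n)$ are dense in $H^1(\Omega)$ and, after subtracting their means, are admissible on each $\Omega_j$.

We apply \eqref{strict} and \eqref{ball} with $K=0$ and $\Lambda=1/R$, and pass to the limit:
\[
\mu_1(\Omega)\ge\sigma_1(R-\rho(\Omega))>\sigma_1(0)\ge\mu_1(B_R). \qedhere
\]
\end{proof}

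Theorem \ref{heat} also controls the gradient of every solution of the heat equation.

\begin{corollary}\label{gradient}
Let $M$ satisfy the assumptions of Theorem \ref{main} with $K=0$ and $\Lambda=1/R$. Every solution of the Neumann heat equation with Lipschitz initial datum $u_0$ satisfies
\[
\Lip\big(u(\cdot,t)\big)\le\sqrt e\;e^{-\mu_1(B_R)t}\,\Lip(u_0),\qquad t\ge0 .
\]
\end{corollary}

\begin{proof}
We may replace $R$ by a larger number and pass to the limit at the end. So we can assume that $\rho(M)<R$. Take $\theta=1$ and $\Psi(s)=s$. By Lemma \ref{ode}(ii) we have $G\le G(R)=\eta/R^2$, and therefore
\[
\log\frac{\max\phi}{\min\phi}=\int_a^Rt\,G(t)\,dt\le\frac12 .
\]
Thus \eqref{decay} gives the estimate with the rate $\sigma_\eta(a)$. We let $\eta\uparrow1$ and recall that $\sigma_1(a)>\mu_1(B_R)$.
\end{proof}

\subsection{Comparison of estimate \eqref{estimate} with earlier results}

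We first look at the other endpoint of \eqref{interp}. For $\theta=0$ we have $\sigma_0=0$, and $\lambda_0(d(M)/2)$ is the sharp diameter bound of \cite{Kr,CW,BQ}. When $K=0$ it equals $\pi^2/d(M)^2$, so we recover \eqref{PW}. For $\theta=1$ and $K>0$, letting $\Lambda\to0$ gives the bound $\mu_1\ge nK$ of Lichnerowicz type \cite{E1}, whose extremal is the hemisphere. These classical results need only a bound on the Ricci curvature, but they gain nothing from a positive value of $\Lambda$.

\medskip

Next let $K=0$ and $\Lambda=1$. The constant $\mu_1(B_1)$ is the square of the first positive zero of $\big(t^{1-n/2}J_{n/2}(t)\big)'$. It is about $3.39$ for $n=2$ and $4.33$ for $n=3$, and in general
\[
n+1\le\mu_1(B_1)\le n+2 .
\]
The upper bound follows from \eqref{ball} with $\phi=1$. For the lower bound, take any $R>1$ and $\Lambda=1/R$. Evaluating \eqref{riccati} at $R$ with $\theta=1$, and using $G'(R)>0$, gives $\sigma_1(R-1)>(n+1)/R^2$. We then apply \eqref{strict} to $B_1$ and let $R\downarrow1$.

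On the unit ball, \eqref{PW} gives $\pi^2/4$ in every dimension. Testing $K_n(B_1)$ with a half-ball shows that \eqref{BCT} gives at most
\[
\left(\frac{2\,\omega_{n-1}\,j_{n/2-1,1}}{n\,\omega_n}\right)^2,
\]
where $j_{n/2-1,1}$ is the first positive zero of $J_{n/2-1}$. This is about $2.34$ for $n=2$, and it is asymptotic to $n/(2\pi)$ as $n\to\infty$.

Earlier bounds that involve the boundary curvature, such as those in \cite{GS,BJ}, rest on formulas of Bochner--Reilly type. In its simplest form this method bounds $\mu_1(M)$ from below by the first Robin eigenvalue of $M$ with parameter one, and hence by that of $B_1$ \cite{Sa}. The latter is smaller than $n$. It corresponds to the radial equation in dimension $n$, and the two missing dimensions are supplied in our proof by \eqref{three}.

\medskip

Finally we comment on the hypotheses. The curvature bound cannot be replaced by the inclusion $\Omega\subset B_1$, even for convex sets, since thin boxes around a diameter have $\mu_1$ close to $\pi^2/4$. For $n\ge3$ it cannot be replaced by a bound on the mean curvature either. Indeed, long thin ellipsoids have arbitrarily large mean curvature and arbitrarily small $\mu_1$.

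Our result covers only the first eigenvalue of the linear problem. For $n\ge3$ we do not know whether \eqref{estimate} extends to higher eigenvalues, or to the $p$-Laplacian treated in \cite{BCT}. Nor do we know whether a bound on the Ricci curvature suffices. For the Steklov problem it does not \cite{SWW,GH}.

\end{document}
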